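\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BH}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Collapse to extremal Myers--Perry black holes]{Collapse to extremal Myers--Perry black holes and the third law in five-dimensional vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The third law of black hole mechanics asserts that a black hole cannot become extremal in finite time. Numerical work of Crump, Gadioux, Reall and Santos indicates that it fails for the vacuum Einstein equations in five dimensions.

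We prove this, and we allow a cosmological constant $\Lambda$ of either sign. We construct smooth vacuum data on $\R^4$ which collapse to an exact Schwarzschild black hole and later become an exactly extremal Myers--Perry black hole with equal angular momenta. The two horizon areas can be prescribed, subject only to the second being larger. For $\Lambda<0$ we assume an explicit bound on the size of the final black hole. We show that some bound is necessary in our symmetry class, where sufficiently large extremal black holes cannot form at all.
\end{abstract}

\maketitle

\section{Introduction}

Crump, Gadioux, Reall and Santos \cite{CGRS} recently gave numerical evidence that the third law of black hole mechanics is false for the five-dimensional vacuum equations
\begin{align}\label{einstein}
\operatorname{Ric}(g)=\tfrac23\Lambda g
\end{align}
with $\Lambda=0$. Here the \emph{third law} is the statement of Bardeen, Carter and Hawking \cite{BCH}, as formulated by Israel \cite{Israel}, that a subextremal black hole cannot become extremal in finite advanced time. Kehle and Unger \cite{KU} disproved it for a charged scalar field by gluing along the event horizon, in the framework of Aretakis, Czimek and Rodnianski \cite{ACR}. Czimek \cite{Czimek} has since disproved it in four-dimensional vacuum with $\Lambda=0$. For matter models with $\Lambda\neq0$, see \cite{GRS,Tapia}.

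In the numerical solutions of \cite{CGRS}, an extremal Myers--Perry black hole forms either from a very small Schwarzschild black hole or directly from gravitational waves, and finitely many derivatives are matched at the horizon. To our knowledge, the existence of such solutions has not been proved. We prove it here, with both stages in a single $C^\infty$ spacetime, with an arbitrary ratio of horizon areas, and for all signs of $\Lambda$.

Throughout, ``Schwarzschild'' and ``Myers--Perry'' refer to the five-dimensional solutions with the given $\Lambda$, and the two angular momenta are equal. These solutions and their horizon radius $\varrho_+$ are recalled in Section~\ref{Sdef}. The following two results are stated in full as Theorems~\ref{thm-main} and~\ref{thm-nogo}.

\begin{thm}\label{intro1}
Let $\BH$ be an extremal Myers--Perry black hole. If $\Lambda<0$, assume that
\begin{align}\label{size}
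|\Lambda|\varrho_+^2<6+4\sqrt6 .
\end{align}
Let $\BH_o$ be any Schwarzschild black hole of smaller horizon area. Then there are smooth vacuum initial data on $\R^4$, lying entirely outside the black hole region, which collapse to form the apparent horizon of $\BH_o$. From a later finite advanced time on, the event horizon and its exterior are exactly those of $\BH$.
\end{thm}

\begin{remark}
The ratio of the two areas can be arbitrarily close to $1$, which is the limit allowed by the area theorem. A non-rotating black hole can therefore be spun up to extremality by gravitational waves in finite time, at an arbitrarily small cost in entropy.
\end{remark}

Our solutions have the $SU(2)\times\mathbb{Z}_4$ symmetry used in \cite{CGRS}. In this class, a condition such as \eqref{size} cannot be dropped.

\begin{thm}\label{intro2}
Let $\Lambda<0$. If $|\Lambda|\varrho_+^2$ is sufficiently large, then the extremal Myers--Perry black hole does not form in finite advanced time in any $SU(2)\times\mathbb{Z}_4$-symmetric vacuum collapse without antitrapped spheres.
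\end{thm}

Third laws are known for supersymmetric black holes \cite{Reall,MR} and for the BTZ black hole \cite{MRS}, under conditions on the matter. Theorem~\ref{intro2} uses no supersymmetry, but it says nothing about collapse without symmetry. We do not determine the size at which the transition occurs, and we do not claim that \eqref{size} is optimal.

The paper is arranged as follows. Section~\ref{Sdef} introduces null collars, which describe a piece of the event horizon by ordinary differential equations. In Section~\ref{Sglue} we show that a collar matching only two transverse derivatives yields a smooth spacetime. The collars are built in two parts. The first, in Section~\ref{Sslow}, supplies almost all of the angular momentum through a slow change of shape. The second, in Section~\ref{Send}, has small amplitude and reaches extremality in finite time. Theorem~\ref{intro2} is proved in Section~\ref{Slarge}.

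The dimension and the equality of the angular momenta matter because they make the horizon homogeneous. We do not treat unequal angular momenta.

\section{Definitions and background}\label{Sdef}

\subsection{Symmetric spacetimes}

Let $\sigma_1,\sigma_2,\sigma_3$ be the left-invariant forms on $SU(2)$ with the conventions of \cite{CGRS}, so that $\frac14\sum\sigma_i^2$ is the unit round metric. Put $\sigma_\pm=\sigma_1\pm i\sigma_2$. We call a spacetime \emph{symmetric} if it is invariant under $SU(2)$ and under the right translation that reverses $\sigma_1$ and $\sigma_2$. The orbits are called \emph{spheres}, except for a possible timelike line of fixed points, the \emph{centre}. Away from the centre,
\begin{align*}
g=-\Omega^2dU\,dV+\frac{r^2e^{B}}4\Big[X\sigma_+\sigma_-+\Re(\bar\Phi\sigma_+^2)+e^{-3B}(\sigma_3+2A\,dU)^2\Big],
\end{align*}
where $X=\sqrt{1+|\Phi|^2}$. The functions $\Omega,r,B,A$ of $(U,V)$ are real and $\Phi$ is complex. A sphere has area $2\pi^2r^3$ and \emph{shape} $\phi=(B,\Phi)$. It is \emph{normal} if $r_U<0<r_V$, in which case it is neither trapped nor antitrapped.

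We give the space $\R\times\C$ of shapes the metric
\begin{align*}
|d\phi|^2=\frac12dB^2+\frac{|d\Phi|^2+(\Im\bar\Phi\,d\Phi)^2}{6(1+|\Phi|^2)},
\end{align*}
and we define
\begin{align*}
W(r,J,\phi)=\frac13\Big[4e^{-B}X-e^{-4B}-4e^{2B}\Big(|\Phi|^2+\frac{J^2}{r^6}\Big)-\Lambda r^2\Big].
\end{align*}
Write $D_U\Phi=\Phi_U+4iA\Phi$, $D_UB=B_U$ and $D_V=\partial_V$. Then \eqref{einstein} is equivalent to the constraints
\begin{align}\label{constraints}
\begin{aligned}
\partial_V(\Omega^{-2}r_V)&=-r\Omega^{-2}|D_V\phi|^2, & J_V&=r^3\Im(\bar\Phi D_V\Phi),\\
\partial_U(\Omega^{-2}r_U)&=-r\Omega^{-2}|D_U\phi|^2, & J_U&=-r^3\Im(\bar\Phi D_U\Phi),
\end{aligned}
\end{align}
together with
\begin{align}\label{evolution}
\begin{split}
&A_V=2e^{2B}\Omega^2Jr^{-5},\qquad (r^2r_U)_V=-\tfrac12\Omega^2rW,\\
&(\log\Omega^2)_{UV}=\frac{6r_Ur_V}{r^2}-3\langle D_U\phi,D_V\phi\rangle+\frac{\Omega^2}{2r^2}(3W-rW_r),\\
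&\tfrac12(\nabla_UD_V+\nabla_VD_U)\phi+\frac3{2r}(r_VD_U\phi+r_UD_V\phi)=\frac{\Omega^2}{4r^2}\grad W .
\end{split}
\end{align}
Here $\nabla$ combines $D$ with the Levi-Civita connection of the space of shapes, and the gradient is taken in $\phi$. The function $J$ is the angular momentum of a sphere, up to a constant factor. For $\Lambda=0$ these are equations (9a)--(9i) of \cite{CGRS}. The cosmological constant contributes only the last term of $W$.

We use two standard existence results.

\begin{enumerate}[(A)]\itemsep1ex
\item Suppose smooth data satisfying \eqref{constraints} are given on a compact segment of $\{U=0\}$ and on an ingoing segment crossing it. Then there is a unique smooth solution on a strip $|U|<\eta$ along the whole outgoing segment, and it depends smoothly on parameters (see \cite{Luk,KU}). Indeed, the lower order terms in \eqref{evolution} are affine in the $U$-derivatives, so Picard iteration converges on a thin strip. In two variables, the iteration works in each of the four quadrants.

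\item (Cauchy stability \cite{HKM}.) Let $\Sigma$ be a compact spacelike ball in a smooth solution $g_0$, and let $K$ be a compact subset of the interior of its domain of dependence. Suppose smooth vacuum data on $\Sigma$ converge to those of $g_0$ in $H^\sigma\times H^{\sigma-1}$ for some real $\sigma>3$. Then their developments, in wave gauge relative to $g_0$, eventually exist and are smooth near $K$, and converge there to $g_0$ in $C^1$. They inherit the symmetry of the data, and they equal $g_0$ on the domain of dependence of any region where the data are unchanged.
\end{enumerate}

\subsection{Myers--Perry black holes}

The solutions with equal angular momenta \cite{MP,HHT} can be written as in \cite{KLR}:
\begin{gather*}
g=-\frac FH\,dt^2+\frac{d\varrho^2}F+\frac{\varrho^2}4\Big[\sigma_+\sigma_-+H\Big(\sigma_3-\frac{2ma}{\varrho^4H}\,dt\Big)^2\Big],\\
H=1+\frac{ma^2}{\varrho^4},\qquad F=H-\frac{\Lambda\varrho^2}6-\frac m{\varrho^2}\Big(1+\frac{\Lambda a^2}6\Big),\qquad m>0.
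\end{gather*}
They have $r^6=\varrho^6H$, $e^{-3B}=H$, $\Phi=0$ and $J^2=m^2a^2$. The horizon lies at a root $\varrho_+$ of $F$ with $F>0$ immediately to its right. The \emph{exterior} is the adjacent region where $F>0$. We write $r_+$, $J_+$ and $\phi_+=(B_+,0)$ for the values on the future horizon. Two cases will occur.

\begin{enumerate}[(a)]\itemsep1ex
\item \emph{Schwarzschild:} $a=0$ and $F'(\varrho_+)>0$. Then $\phi=0$, $J=0$ and $\Lambda r_+^2<3$.
\item \emph{Extremal:} $F'(\varrho_+)=0<F''(\varrho_+)$. With $x=H(\varrho_+)=e^{-3B_+}$, these conditions give
\begin{align}\label{ext}
x=2-\frac{\Lambda\varrho_+^2}3>\frac43,\qquad J_+^2=\frac{x(x-1)}2\,r_+^6,\qquad \Lambda r_+^2=3x^{1/3}(2-x).
\end{align}
The hypothesis of Theorem~\ref{intro1} says that $x<x_*:=4+\frac43\sqrt6$.
\end{enumerate}

\subsection{Null collars}

On an outgoing null hypersurface we choose $V$ affine, so that $\Omega=1$, and we denote $\partial_V$ by a prime. Set $\Lb=\Omega^{-2}D_U$ and
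\begin{align*}
Y=-4r^2\Lb r,\qquad \phi_k=(B_k,\Phi_k)=(\Lb^kB,\Lb^k\Phi),\quad k=1,2.
\end{align*}
Then
\begin{align}\label{collar}
r''=-r|\phi'|^2,\qquad J'=r^3\Im(\bar\Phi\Phi'),\qquad Y'=2rW,
\end{align}
and $Yr'=r^2g(\nabla r,\nabla r)$.

The last equation of \eqref{evolution} is an affine ordinary differential equation for $\phi_1$. Differentiate it in $U$, and eliminate $J_U$, $\Lb^2r$ and the mixed derivatives using \eqref{constraints} and \eqref{evolution}. This gives an affine equation for $\phi_2$. Hence the \emph{state}
\begin{align*}
Z=(r,r',J,Y,\phi_1,\phi_2)
\end{align*}
obeys a system $Z'=\mathcal F(Z,\phi,\phi')$ with $\mathcal F$ smooth for $r>0$. A \emph{collar} is a smooth \emph{profile} $\phi(V)$ on a compact interval, together with a solution of this system. The solution exists as long as $r>0$. For $c>0$, passing to the affine parameter $cV$ changes the state to
\begin{align}\label{boost}
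(r,\;c^{-1}r',\;J,\;cY,\;c\phi_1,\;c^2\phi_2).
\end{align}

In a black hole $\BH$ of type (a) or (b), $B$ is a function of $r$. By \eqref{constraints}, its horizon therefore has $B_k=\beta_kY^k$ for constants $\beta_1,\beta_2$, which vanish in case (a). We measure the failure of a state to be a horizon state of $\BH$ by
\begin{align*}
\D=\big(r-r_+,\;r',\;J-J_+,\;B_1-\beta_1Y,\;B_2-\beta_2Y^2,\;\Phi_1,\;\Phi_2\big)\in\R^5\times\C^2 .
\end{align*}

A state $(r_0,r_0',0,Y_0,0,0)$ is \emph{stably joined to $\BH$} if there is a smooth family of collars on a fixed interval, indexed by small $\lambda\in\R^4$, such that
\begin{enumerate}[(i)]\itemsep1ex
\item $\phi=0$ near the initial point, where $(r,r',J,Y)=(r_0,r_0',0,Y_0)+\lambda$ and $\phi_1=\phi_2=0$,
\item $Y>0$ throughout, and
\item $\phi=\phi_+$ near the final point, where $\D=0$.
\end{enumerate}

Finally, a \emph{regular cone} is the future light cone of a point of the centre, truncated at a sphere, on which $Y>0$ away from the vertex. It \emph{ends in $\BH$} if a neighbourhood of its last sphere is isometric to a neighbourhood of a sphere on the future horizon of $\BH$, with the cone corresponding to the horizon.

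\section{Gluing via a thin spacelike layer}\label{Sglue}

A collar matches only two transverse derivatives. We keep the spacetime smooth by solving backwards from the black hole and cutting off the unmatched derivatives in a thin layer. The layer is small in $H^\sigma$ for $\sigma<7/2$, so (B) carries it back to the centre. This use of Cauchy stability is due to Kehle and Unger \cite{KU}.

Consider a symmetric spacelike hypersurface with outward arc length $s$, in the gauge where the one-form $A\,dU$ pulls back to zero. Write its unit tangent and future unit normal as $L-\Lb$ and $L+\Lb$, with $L$ and $\Lb$ null. Let $\varkappa$ be the radial component of the second fundamental form, and put $P=Lr$, $N=-\Lb r$ and $\pi=D_{L+\Lb}\phi$. By \eqref{constraints} and \eqref{evolution}, the vacuum constraint equations are
\begin{align}\label{spacelike}
\begin{split}
r_s&=P+N,\qquad\qquad J_s=r^3\Im(\bar\Phi\,\pi_\Phi),\\
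P_s&=\frac{W-4PN}{2r}+\varkappa P-\frac r4|\pi+\phi_s|^2,\\
N_s&=\frac{W-4PN}{2r}-\varkappa N-\frac r4|\pi-\phi_s|^2 .
\end{split}
\end{align}
The functions $\phi,\pi,\varkappa$ are free. The induced metric is a smooth function of $(r,\phi)$, and the second fundamental form is a smooth function of $(r,\phi,P,N,J,\pi,\varkappa)$.

\begin{lemma}[Cut-off lemma]\label{lemma-cut}
Let $\Sigma$ be a symmetric spacelike ball with boundary at $s=d>0$, and let $S=\{s=0\}$. Suppose that
\begin{enumerate}[(i)]\itemsep1ex
\item the spacetime has $\phi=0$ and $J=0$ near $\{|s|\leq d\}$, and
\item the state of $S$, taken with $\partial_V=L$, is stably joined to $\BH$.
\end{enumerate}
Then for small $\ve>0$ there are smooth symmetric vacuum data on $\Sigma$ which
\begin{enumerate}[(I)]\itemsep1ex
\item equal the original data for $s\leq-2\ve$,
\item converge to them in $H^\sigma\times H^{\sigma-1}$ as $\ve\to0$, for $3<\sigma<7/2$, and
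\item agree near $S$ with data induced in a smooth vacuum spacetime that contains an outgoing null segment with $Y>0$, starting at $S$ and ending in $\BH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the collars from (ii) slightly to the past by $\phi=0$. At the final sphere, prescribe the data of an ingoing null segment of $\BH$ crossing the horizon, normalised so that the values of $Y$ agree. By (A) we obtain smooth spacetimes $\mathcal N_\lambda$ around the collars, equal to $\BH$ near the final sphere. Since $\D=0$ there, the state of $\mathcal N_\lambda$ agrees with that of the collar along its whole length.

In particular, $\phi$ and $D\phi$ vanish at the initial sphere. If $\lambda=0$, so do all second derivatives of $\phi$. For the pure derivatives this follows from $\phi''=\phi_2=0$, and for the mixed ones from \eqref{evolution} and $\grad W(r,0,0)=0$.

In $\mathcal N_\lambda$, take the spacelike hypersurface through the initial sphere which has $L=\partial_V$ there and the same function $\varkappa(s)$ as $\Sigma$. Let $\phi_\lambda,\pi_\lambda$ be its free data, defined for small $|s|$. Fix a smooth function $\zeta$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Solve \eqref{spacelike} on $[-d,d]$ with
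\begin{align*}
\phi=\zeta(s/\ve)\phi_\lambda,\qquad \pi=\zeta(s/\ve)\pi_\lambda,
\end{align*}
starting from the values of $(r,P,N,J)$ that $\mathcal N_\lambda$ has at $s=0$. Then (III) holds by uniqueness for ordinary differential equations.

Let $G_\ve(\lambda)$ be the value of $(r,P,N,J)$ at $s=-d$, and define $G_0$ in the same way with $\phi=\pi=0$. The map $G_0$ is a local diffeomorphism, and $G_0(0)$ is the original value on $\Sigma$. The functions $\phi,\phi_s,\pi$ are uniformly bounded and supported in $|s|\leq2\ve$, so $G_\ve-G_0=O(\ve)$ uniformly in $\lambda$. Brouwer's theorem gives $\lambda=O(\ve)$ with $G_\ve(\lambda)=G_0(0)$. This choice yields (I).

For this $\lambda$, the second derivatives of the shape at $S$ are $O(\ve)$. By Taylor's theorem,
\begin{align*}
|\partial_s^k\phi|\leq C\ve^{3-k},\qquad |\partial_s^k\pi|\leq C\ve^{2-k},\qquad k\leq4.
\end{align*}
Interpolating between integer orders gives
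\begin{align*}
\|\phi\|_{H^\sigma}+\|\pi\|_{H^{\sigma-1}}\leq C\ve^{7/2-\sigma}.
\end{align*}
Moreover $\phi$, $|\pi\pm\phi_s|^2$ and $\bar\Phi\pi_\Phi$ tend to zero in $C^2$. By \eqref{spacelike}, $(P,N,J)$ converges in $C^3$ and $r$ converges in $C^4$. This proves (II).
\end{proof}

\begin{prop}\label{prop-glue}
Let $\Sigma$ and $S$ be as in Lemma~\ref{lemma-cut}, in a smooth symmetric vacuum spacetime. Suppose that $S$ is the last sphere of a regular cone $C_0$, and that the compact region $K$ between $C_0$ and $\Sigma$ lies in the interior of the domain of dependence of $\Sigma$. Then there is a smooth symmetric vacuum spacetime such that
\begin{enumerate}[(I)]\itemsep1ex
\item it contains a regular cone $C$ which passes through $S$ and ends in $\BH$, and
\item it contains the region between $C$ and the part of $\Sigma$ inside $S$. There the metric is arbitrarily $C^1$-close to the original one, and equal to it on a fixed neighbourhood of any given sphere of $\Sigma$ strictly inside $S$.
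\end{enumerate}
\end{prop}

\begin{proof}
Apply (B) to the data from Lemma~\ref{lemma-cut}. The future light cones of central points near the vertex of $C_0$ are symmetric and converge to the original ones. For small $\ve$, one of them therefore passes through $S$.

Up to a constant, $r^6$ is the Gram determinant of the Killing fields, which are linear in suitable coordinates near the centre. Hence $C^1$ convergence of the metrics implies uniform convergence of $dr$ on the complement of the centre. The derivative of $r$ along a normalised ingoing null normal is negative and bounded away from zero near $C_0$. It follows that the new cone is regular.

By part (III) of the lemma and local uniqueness, a neighbourhood of $S$ in this development is isometric to a neighbourhood of $S$ in $\mathcal N_\lambda$. We keep a thin neighbourhood of the region between the new cone and $\Sigma$, and a thin neighbourhood of the null segment in $\mathcal N_\lambda$. Identifying them near $S$ gives the required spacetime.
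\end{proof}

\section{Slow collars}\label{Sslow}

In \eqref{collar}, the change of $J$ is linear in $\phi'$, whereas the focusing is quadratic. Running slowly through a path of shapes therefore changes $J$ at almost no cost in area. This is a null version of the collars that Mantoulidis and Schoen \cite{MS} build over area-preserving paths of metrics, with $W>0$ in the role of their stability condition. Physically, it resembles the reversible transformations of Christodoulou \cite{Chr}.

\begin{lemma}\label{lemma-path}
Suppose that $W(r_*,J_*,\phi_*)>0$ and $\Phi_*\neq0$. Then there is a smooth path $c:[0,1]\to\R\times\C$ from $0$ to $\phi_*$, constant near its ends, such that
\begin{align*}
J_c(s):=r_*^3\int_{c|_{[0,s]}}\Im(\bar\Phi\,d\Phi)
\end{align*}
satisfies $J_c(1)=J_*$ and $W(r_*,J_c(s),c(s))>0$ for all $s$.
\end{lemma}

\begin{proof}
We describe the path backwards, in steps along which $W$ does not decrease. First rotate the phase of $\Phi$ through the angle $-J_*/(r_*^3|\Phi_*|^2)$. This moves $J_c$ monotonically from $J_*$ to $0$.

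From now on keep the phase fixed, so that $J_c=0$. With $y=e^{-3B}$,
\begin{align}\label{W0}
3W(r,0,\phi)+\Lambda r^2=y^{-2/3}\big[4-(y-2X)^2\big].
\end{align}
Move $X$ to $\max\{1,y/2\}$ with $y$ fixed. If $y>2$, decrease $y$ to $2$ while keeping $X=y/2$. We now have $\Phi=0$, and \eqref{W0} equals $4y^{1/3}-y^{4/3}$. This increases as $y$ moves towards $1$, where $\phi=0$. The path is piecewise smooth, and a reparametrisation makes it smooth.
\end{proof}

The same argument shows that
\begin{align}\label{Wmax}
W\leq1-\tfrac13\Lambda r^2
\end{align}
for all $J$ and $\phi$.

\begin{prop}\label{prop-slow}
Let $(r_*,J_*,\phi_*)$ be as in Lemma~\ref{lemma-path}. Let $0<r_0<r_*$, and let $r_0'$, $Y_0$, $r_*'$ be positive. Then there is a sequence of collars such that
\begin{enumerate}[(I)]\itemsep1ex
\item $\phi=0$ near the initial point, and the initial state is $(r_0,r_0',0,Y_0,0,0)$ up to \eqref{boost},
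\item $Y>0$ throughout, and
\item the final shapes converge to $\phi_*$ and the final states to $(r_*,r_*',J_*,0,0,0)$.
\end{enumerate}
\end{prop}

\begin{proof}
For large $T$, set $t=\log V$ and $\phi=c(1+t/T)$ on $e^{-T}\leq V\leq1$. Solve for $r$ backwards from $r(1)=r_*$ and $r'(1)=0$. The function $p=Vr'/r$ satisfies
\begin{align*}
\frac{dp}{dt}=p(1-p)-\Big|\frac{d\phi}{dt}\Big|^2,\qquad p|_{t=0}=0,\qquad \Big|\frac{d\phi}{dt}\Big|^2\leq\frac C{T^2}.
\end{align*}
If $C/T^2<1/4$, then $p$ stays in $[0,\frac12]$ as $t$ decreases. Integrating the equation gives $\int p\,dt\leq2C/T$, so $r=r_*+O(1/T)$. Solving for $J$ forwards from $0$, we get $J=J_c+O(1/T)$. Thus $W>0$ on the whole interval when $T$ is large.

At $V=e^{-T}$ we have $r>r_0$, and $r'>0$ because $c$ is not constant. Extend the profile to the left by $\phi=0$. There $r$ is affine, and we stop when it reaches $r_0$. On this piece $W=1-\Lambda r^2/3$, which is positive by \eqref{Wmax} because $r<r_*$. At the left endpoint choose $Y$ with $Yr'=Y_0r_0'$, and set $\phi_1=\phi_2=0$. This gives (I), and (II) follows from $Y'=2rW>0$.

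Now fix $T$, and let $V_1$ be the first zero of $r'$. The functions $r,J,\phi$ are constant on $[V_1,1]$. Truncate the collar at some $V<V_1$, and rescale it by \eqref{boost} with the factor $r'(V)/r_*'$. As $V\uparrow V_1$, this factor tends to zero, while $Y,\phi_1,\phi_2$ remain bounded before rescaling. The final shape and state therefore tend to $\phi_*$ and $(r_*,r_*',J(1),0,0,0)$. Since $J(1)\to J_*$ as $T\to\infty$, a diagonal sequence satisfies (III).
\end{proof}

\section{Collars ending on a horizon}\label{Send}

In this section $\BH$ is of type (a) or (b). Rescaling the metric and $\Lambda$, we assume $r_+=1$. By Proposition~\ref{prop-slow}, it is enough to reach $\BH$ from a state with $Y=0$, $\phi_1=\phi_2=0$ and $W>0$, in a way that survives perturbation.

We start from the \emph{reference collar} on $[0,1]$,
\begin{align*}
\phi=\phi_+,\quad r=1,\quad J=J_+,\quad Y=2WV,\quad\phi_1=\phi_2=0.
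\end{align*}
It has $\D=0$. In case (a) it is the horizon, starting at the bifurcation sphere. In case (b), equation \eqref{ext} gives, at $(1,J_+,\phi_+)$,
\begin{align}\label{Wvalues}
W=W_B=0,\qquad W_r=2x^{1/3}(3x-4),\qquad W_{BB}=-4x^{1/3}(2x-1).
\end{align}
Thus $Y\equiv0$ in case (b), and the main task is to make it positive.

\subsection{Transverse derivatives}

\begin{lemma}\label{lemma-linear}
Vary one component, $B$ or $\Phi$, of the reference profile by a function $f$ vanishing near $V=1$, keeping the initial state fixed. Then the first variations $f_1,f_2$ of the transverse derivatives of that component satisfy
\begin{align*}
f_1(1)=c_1\int_0^1f\,dV,\qquad f_2(1)=c_2\int_0^1Vf\,dV+c_3\int_0^1f\,dV,
\end{align*}
where the constants depend on the component and $c_1c_2\neq0$. The other entries of the state do not vary to first order.
\end{lemma}

\begin{proof}
The last claim follows from \eqref{collar}, from $\grad W=0$, and from the symmetry $\Phi\mapsto-\Phi$.

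\emph{Case (a).} For either component, the linearised equation is
\begin{align*}
f_{UV}+\frac3{2r}(r_Vf_U+r_Uf_V)+\frac{2\Omega^2}{r^2}f=0.
\end{align*}
Put $\kappa=W/2>0$, and choose $U$ so that $(\log\Omega^2)_U=0$ at $V=0$. Along the collar, \eqref{constraints} and \eqref{evolution} give
\begin{align*}
r_U=-\kappa V,\qquad(\log\Omega^2)_U=(1+\kappa)V,\qquad r_{UU}=-\kappa(1+\kappa)V^2.
\end{align*}
Therefore
\begin{align*}
f_1&=\tfrac32\kappa Vf-(2+\tfrac32\kappa)\int_0^Vf,\\
f_{UU}'&=\tfrac32\kappa(Vf_1)'+\tfrac32\kappa(1+2\kappa)V^2f'-2f_1-2(1+3\kappa)Vf,
\end{align*}
and $f_2=f_{UU}-(1+\kappa)Vf_1$. Integration yields $c_1=-(2+\frac32\kappa)$ and $c_2=-3(2\kappa+1)(\kappa+2)$.

\emph{Case (b).} Now $r_U=r_V=r_{UV}=0$ along the collar, $(\log\Omega^2)_{UV}=-\frac12W_r$, and $[D_V,D_U]\Phi=8ix^{-2/3}J_+\Phi$. The linearised equations become
\begin{align*}
f_1'=\mu_1f,\qquad f_2'=\mu_2f_1 .
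\end{align*}
For $B$, we find from \eqref{Wvalues} that
\begin{align*}
\mu_1=\tfrac12W_{BB}<0,\qquad\mu_2=\mu_1+\tfrac12W_r=-x^{1/3}(x+2)<0.
\end{align*}
For $\Phi$, we find
\begin{align*}
\mu_1=x^{-2/3}(2x-4+4iJ_+),\qquad \mu_2=\mu_1+\tfrac12W_r+8ix^{-2/3}J_+,
\end{align*}
and both have non-zero imaginary part. In either case $c_1=\mu_1$ and $c_2=-\mu_1\mu_2$.
\end{proof}

\subsection{The final collar}

We perturb the reference collar by a small multiple of a power law with exponent $-\frac12+i\omega$. This exponent is critical for Hardy's inequality and is associated with the Breitenlohner--Freedman bound of the near-horizon geometry. For charged scalar fields, the relevance of that bound to extremal gluing appears in \cite{Threshold}; see also \cite{Schneider,HP}. As in the work of Czimek and Rodnianski \cite{CR}, the quantities that are conserved to first order are adjusted at second order.

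\begin{lemma}\label{lemma-end}
Let $\BH$ be of type (a), or of type (b) with $x<x_*$. There is a smooth family of collars on $[0,1]$, indexed by small $\alpha\in\R^9$, such that
\begin{enumerate}[(I)]\itemsep1ex
\item the profile is independent of $\alpha$ on $[0,\frac14]$ and equals $\phi_+$ near $1$,
\item the initial state is a fixed $(r_*,r_*',J_*,0,0,0)$, where $r_*'>0$ and $r_*$ is as close to $r_+$ as we wish,
\item $\Phi\neq0$ and $W>0$ at $V=0$, and $Y>0$ on $(0,1]$, and
\item the map $\alpha\mapsto\D|_{V=1}$ vanishes at $0$ and has invertible derivative there.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta\in(0,1)$, $z=V+\delta$ and $\gamma=-\frac12+i\omega$. We take $\omega=0$ in case (a), and
\begin{align*}
\omega=\frac{8J_+}{x(3x-4)}
\end{align*}
in case (b). Choose a smooth function $\varphi$ which equals $z^\gamma$ on $[0,\frac12]$, vanishes on $[\frac34,1]$, and satisfies
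\begin{align}\label{moments}
\int_0^1\varphi\,dV=\int_0^1V\varphi\,dV=0.
\end{align}
Since $V^{-1/2}$ is integrable, we can do so with $\|\varphi\|_{C^1[1/2,1]}$ bounded independently of $\delta$. Define
\begin{align*}
\hat r(V)=\frac16\int_V^1(v-V)|\varphi'(v)|^2dv,\qquad\hat J(V)=\int_V^1\Im(\bar\varphi\varphi')\,dv .
\end{align*}

\emph{Matching.} Let $\xi$ be complex and $b$ real, both smooth and supported in $(\frac14,\frac12)$. Consider the collar with profile
\begin{align*}
\Phi=\ve(\varphi+\xi),\qquad B=B_++\ve^2b
\end{align*}
and initial state
\begin{align*}
\big(1-\ve^2\hat r(0),\;-\ve^2\hat r'(0),\;J_+-\ve^2\hat J(0),\;0,0,0\big).
\end{align*}
The five real components of $\D|_{V=1}$ are even in $\ve$, the two complex ones are odd, and all vanish at $\ve=0$. Divide them by $\ve^2$ and $\ve$ respectively. For $(\xi,b)$ in any finite-dimensional space, the resulting map $\D_\ve(\xi,b)$ extends smoothly to $\ve=0$.

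By \eqref{collar}, the first three components of $\D_0$ are independent of $b$ and vanish at $\xi=0$. By Lemma~\ref{lemma-linear} and \eqref{moments}, the same holds for the complex components. The remaining two are affine in $b$, with linear part onto $\R^2$, again by Lemma~\ref{lemma-linear}. Hence $\D_0(0,b_0)=0$ for some $b_0$.

Consider the derivatives in $\xi$ of the seven real components that do not depend on $b$. After integration by parts, they are invertible linear combinations of the real $L^2$ products of $\xi$ with
\begin{gather*}
\varphi''=\gamma(\gamma-1)z^{\gamma-2},\qquad(z\varphi')'=\gamma^2z^{\gamma-1},\qquad i\varphi'=i\gamma z^{\gamma-1},\\
1,\qquad i,\qquad z,\qquad iz .
\end{gather*}
Since $\Re\gamma=-\frac12$, these functions are linearly independent over $\R$ on $(\frac14,\frac12)$. The derivative of $\D_0$ at $(0,b_0)$ is therefore onto. Restrict it to a nine-dimensional affine space on which it is invertible. The implicit function theorem gives a non-degenerate zero of $\D_\ve$ for small $\ve>0$, and this zero tends to $(0,b_0)$ as $\ve\to0$. Centring $\alpha$ at it, we obtain (I), (II) and (IV), as well as $\Phi(0)\neq0$.

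\emph{Positivity.} In case (a), $W>0$ on the reference collar, so (III) holds for small $\ve$. In case (b), expand $W$ using \eqref{Wvalues}. Since $W_B=0$, the function $b$ does not contribute at order $\ve^2$, and $3x^{2/3}\ve^{-2}W$ converges uniformly to
\begin{align*}
w=(2x-4)|\varphi|^2+8J_+\hat J-6x(3x-4)\hat r .
\end{align*}
With errors bounded independently of $\delta$, we have on $[0,1]$
\begin{align*}
|\varphi|^2=\frac1z+O(1),\qquad\hat J=\frac\omega z+O(1),\qquad\hat r=\frac{\omega^2+\frac14}{12z}+O(1).
\end{align*}
Thus $w=\Theta/z+O(1)$, where, by \eqref{ext} and the choice of $\omega$,
\begin{align*}
\Theta=2x-4+\frac{16(x-1)}{3x-4}-\frac{x(3x-4)}8=-\frac{3x(3x^2-24x+16)}{8(3x-4)} .
\end{align*}
The quadratic factor has the roots $4\pm\frac43\sqrt6$, so $\Theta>0$ for $\frac43<x<x_*$. By concavity of the logarithm,
\begin{align*}
\int_0^Vw\geq\Theta\log\Big(1+\frac V\delta\Big)-CV\geq\Big[\Theta\log\Big(1+\frac1\delta\Big)-C\Big]V .
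\end{align*}
Fix $\delta$ so small that the bracket exceeds $1$, and then take $\ve$ small. Since $Y(0)=0$ and $Y'=2rW$, this proves (III).
\end{proof}

\begin{prop}\label{prop-join}
Let $\BH$ be as in Lemma~\ref{lemma-end}. Every state $(r_0,r_0',0,Y_0,0,0)$ with $0<r_0<r_+$, $r_0'>0$ and $Y_0>0$ is stably joined to $\BH$.
\end{prop}

\begin{proof}
Take the family from Lemma~\ref{lemma-end} with $r_*>r_0$, and let $\phi_*$ be its initial shape. Precede it by a collar from Proposition~\ref{prop-slow}. To make the profile continuous, change it on $[0,\frac14]$ by an amount that tends to zero in $C^1$ along the sequence. Then smooth the corner at $V=0$. For each fixed member of the sequence, the smoothing keeps $\phi'$ bounded and changes it only on an arbitrarily short interval. It therefore changes the state arbitrarily little.

In this way the state at $V=\frac14$ can be made arbitrarily close to that in Lemma~\ref{lemma-end}. By (IV), the map $\alpha\mapsto\D|_{V=1}$ still has a non-degenerate zero near $0$. For this value of $\alpha$, we have $Y>0$ for $V\leq0$. The same holds on a fixed interval to the right of $0$, where $W>0$, and on the rest of $[0,1]$ by continuity.

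Now keep this collar fixed. The implicit function theorem lets $\alpha$ depend smoothly on the initial state so that $\D|_{V=1}$ remains zero. A final rescaling \eqref{boost} gives the prescribed initial state.
\end{proof}

\subsection{Collapse in two stages}

We now apply the construction twice, following the two-stage scheme of \cite{KU}.

\begin{thm}\label{thm-main}
Let $\Lambda\in\R$, and let $\BH$ be an extremal Myers--Perry black hole with equal angular momenta and $x<x_*$. Let $0<r_o<r_+$. Then there is a $C^\infty$ symmetric solution $(\M,g)$ of \eqref{einstein}, with a spacelike hypersurface $\Sigma'\cong\R^4$, such that
\begin{enumerate}[(i)]\itemsep1ex
\item $\Sigma'$ lies strictly outside the event horizon, and all its spheres are normal;
\item outside a compact set, $\Sigma'$ is a slice $\{t=\mathrm{const}\}$ of the exterior of $\BH$;
\item the future Cauchy development of $\Sigma'$ contains a neighbourhood of a horizon sphere of the Schwarzschild black hole with area radius $r_o$, and this is the outermost marginally trapped sphere at its advanced time;
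\item from a later advanced time on, the event horizon and its exterior are isometric to those of $\BH$.
\end{enumerate}
The event horizon is the future light cone of a central point, and $r_U<0$ on it.
\end{thm}

\begin{proof}
By \eqref{ext} we have $\Lambda r_o^2<3$, so there is a Schwarzschild black hole $\BH_o$ of type (a) with area radius $r_o$. Start with a small spacelike ball in the solution of constant curvature, and a sphere $S$ in it with $r<r_o$. Propositions~\ref{prop-join} and~\ref{prop-glue} give a smooth spacetime with a regular cone $\{U=0\}$ ending in $\BH_o$.

Choose advanced times $V_o<V_1$ in the part that is exactly $\BH_o$, and let $S_o$ be the sphere $(0,V_o)$. For small $\eta>0$, the set $\{U=-\eta,\,V\leq V_1\}$ is again a regular cone. Its last sphere $S$ lies in the exterior of $\BH_o$, so $r'>0$ and $Y>0$ there, and we may assume $r<r_+$. Choose a symmetric spacelike ball $\Sigma$ that runs from the centre to $S_o$ within $\{0\leq U<\eta\}$, then passes through $S$ and ends just beyond it. For small $\eta$, the region between this cone and $\Sigma$ belongs to the spacetime and lies in the interior of the domain of dependence of $\Sigma$.

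Apply Propositions~\ref{prop-join} and~\ref{prop-glue} again, now with target $\BH$. We obtain a smooth spacetime with a regular cone $C$ ending in $\BH$, in which a neighbourhood of $S_o$ is unchanged. By $C^1$ closeness to $\BH_o$, we have $r_V>0$ on the ingoing segment from $C$ to $S_o$, except at $S_o$ itself.

Relabel $U$ so that $C=\{U=0\}$. Near the end of $C$ the spacetime is exactly $\BH$. We attach the exterior of $\BH$, with a neighbourhood of its horizon, for all later advanced times. Outgoing cones with small $U<0$ enter this exterior, while those with $U\geq0$ do not. Hence $\{U=0\}$ is the event horizon. This proves (iv) and the last assertion.

On the cones with small $U<0$, we have $r_V>0$ where they enter the exterior of $\BH$. By the first equation of \eqref{constraints}, $r_V>0$ at all earlier times too. We also have $r_U<0$ near $C$. Choose $\Sigma'$ to run from the centre through this thin strip into the exterior of $\BH$, and to bend there smoothly into a slice $\{t=\mathrm{const}\}$. This proves (i) and (ii). The causal past of a small neighbourhood of $S_o$, down to $\Sigma'$, is contained in the region we have constructed, which proves (iii).
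\end{proof}

\begin{remark}
The slice $\Sigma'$ is complete and asymptotically flat if $\Lambda=0$, and complete and asymptotically hyperbolic if $\Lambda<0$. If $\Lambda>0$, it extends to the cosmological horizon. In all cases its Cauchy development contains an initial part of the extremal horizon. For $\Lambda<0$, the spacetime continues beyond that development as the stationary solution $\BH$.
\end{remark}

\section{Large black holes with $\Lambda<0$}\label{Slarge}

Suppose that a symmetric black hole forms to the future of a slice on which $r_U<0$. Its event horizon is the light cone of a central point, and \eqref{constraints} propagates $r_U<0$ along ingoing rays. Theorem~\ref{intro2} is therefore the following statement.

\begin{thm}\label{thm-nogo}
There is a constant $x_1$ with the following property. If $\BH$ is an extremal Myers--Perry black hole with $x\geq x_1$, then no smooth symmetric vacuum spacetime contains a regular cone ending in $\BH$.
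\end{thm}

\begin{proof}
Suppose that there is such a cone. Normalise $r_+=1$ and assume $x\geq2$. Let $V_1$ be the first zero of $r'$. By \eqref{collar}, the functions $r,J,\phi$ already have their horizon values at $V_1$. Before $V_1$ we use $\tau=\log r<0$ as parameter, and we define $h>0$ by
\begin{align*}
x^{1/3}(x-1)\,h^2=Yr'/r^2 .
\end{align*}
By \eqref{collar} and \eqref{Wmax}, $\frac d{dr}(Yr')\leq2r(1-\Lambda r^2/3)$. Integrating from the vertex gives $Yr'/r^2\leq1-\Lambda/6$, and hence $h<1$ by \eqref{ext}.

\emph{A bound for $W$.} Set
\begin{align*}
Q=\frac{|J/J_+|^{2/3}}{r^2},\qquad Q_0=1-\frac{x-2}{2(x-1)}(1-r^2)\in[\tfrac12,1],
\end{align*}
and write $e^{-B}=x^{1/3}u$. Dropping the term in $|\Phi|^2$ and using \eqref{ext}, we have
\begin{align*}
3x^{-1/3}W\leq(4uX-u^4)-(x-1)\big(u^4+2Q^3u^{-2}\big)+3(x-2)r^2 .
\end{align*}
The first bracket is at most $3X^{4/3}$, and $u^4+2Q^3u^{-2}\geq3Q^2$. Using also $2Q_0-1\leq Q_0^2$, we deduce from \eqref{collar} that
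\begin{align}\label{hineq}
hh_\tau\leq Q_0^2-Q^2+\frac{X^{4/3}-1}{x-1}-h^2-\frac12h^2|\phi_\tau|^2 .
\end{align}

\emph{A barrier.} Put
\begin{align*}
q=\frac Q{Q_0},\qquad G=\frac{\log X}{48}\geq0,\qquad\Psi=\frac2q-2+G,
\end{align*}
with $\Psi=\infty$ where $J=0$. We claim that $h<\Psi$ for $V<V_1$, provided $x$ is large.

Near the vertex, $J/r^4$ is bounded, since up to a bounded factor it is a component of the second fundamental form of a smooth symmetric slicing. Thus $\Psi\to\infty$ at the vertex. If the claim fails, there is a first point at which $h=\Psi$. At this point $h_\tau\geq\Psi_\tau$ and $0<\Psi<1$. In particular $Q\geq\frac13$ and $G<3$, so $X$ is bounded by an absolute constant. Below, $C$ denotes absolute constants.

The metric on the space of shapes satisfies
\begin{align*}
X_\tau^2+(\Im\bar\Phi\Phi_\tau)^2\leq6|\Phi|^2|\phi_\tau|^2 .
\end{align*}
Since $J_\tau=r^3\Im(\bar\Phi\Phi_\tau)$ and $Q_0$ is non-decreasing, we have
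\begin{align*}
\Psi_\tau\geq\frac4q-\frac{|X_\tau|}{48X}-\frac C{|J_+|}\,|\Im\bar\Phi\Phi_\tau| .
\end{align*}
Multiply by $h=\Psi$ and apply Young's inequality to get
\begin{align*}
h\Psi_\tau\geq\frac{4\Psi}q-\frac12h^2|\phi_\tau|^2-\frac{3|\Phi|^2}{(48X)^2}-\frac{C|\Phi|^2}{J_+^2}.
\end{align*}
Now $|\Phi|^2/X^2=1-X^{-2}\leq96G$. Since $X$ is bounded, $|\Phi|^2$ and $X^{4/3}-1$ are at most $CG$. Comparing with \eqref{hineq} gives
\begin{align}\label{touch}
0\geq\Psi^2+\Big[\frac{4\Psi}q+Q_0^2(q^2-1)\Big]-\Big(\frac18+\frac Cx\Big)G .
\end{align}
The square bracket is at least $G/4$, as we check in three cases.
\begin{itemize}\itemsep1ex
\item If $q\leq1$, then $\Psi\geq1-q^2$ and $\Psi\geq G$, so the bracket is at least $3G$.
\item If $1\leq q\leq4$, it is at least $\Psi+\frac14(2-2/q)\geq G/4$.
\item If $q\geq4$, it is at least $15/4>G$.
\end{itemize}
For $x\geq8C$, inequality \eqref{touch} now contradicts $\Psi>0$. This proves the claim.

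\emph{The end of the cone.} Let $E(V)=\int_V^{V_1}|\phi'|^2$. By \eqref{collar} and the definition of $V_1$, we have $E>0$ for $V<V_1$, and $E\to0$ as $V\uparrow V_1$. From now on, constants may depend on the spacetime. Since $Y(V_1)>0$ and $r'=\int_V^{V_1}r|\phi'|^2$, we have $h^2\geq cE$ near $V_1$ for some $c>0$.

On the other hand, $\Phi(V_1)=0$. The Cauchy--Schwarz inequality and \eqref{collar} give
\begin{align*}
|\Phi|^2+|J-J_+|+(1-r)\leq CE,
\end{align*}
and so $\Psi\leq CE$. The claim then yields $cE\leq h^2<C^2E^2$, which is impossible as $E\to0$.
\end{proof}

\end{document}
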